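\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\C{{\mathbb C}}
\def\eps{\varepsilon}
\def\ii{\mathsf{i}}
\def\mm{\mathbf{m}}
\def\uu{\mathbf{u}}
\def\vv{\mathbf{v}}
\def\Lcal{\mathcal{L}}
\def\Mcal{\mathcal{M}}
\def\dd{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Tightness of the 1-RSB Bound by a Signed Second Moment\\ for Independent Sets in Random Regular Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lelarge and Oulamara \cite{LO} proved that the one step replica symmetry breaking (1-RSB) formula bounds the independence ratio of the random $d$-regular graph from above for every $d$. Ding, Sly and Sun \cite{DSS} proved equality beyond an unspecified degree, and the exact ratio was not known for any specific $d\ge3$.
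We prove equality for every $d\ge200$. For these degrees we also find the exact rate of the upper tail large deviations, up to density about $(2d)^{-1/2}$.
The proof applies the second moment method to a signed partition function with two spin values. It bypasses the description of clusters of independent sets used in \cite{DSS}.

\textbf{keywords}: hard-core model, random regular graphs, replica symmetry breaking, second moment method, large deviations
\end{abstract}

\section{Introduction}

We study the largest independent set of a random $d$-regular graph on $N$ vertices. Bayati, Gamarnik and Tetali \cite{BGT} showed that its density converges to a constant $\alpha^*$, the independence ratio. Two questions follow. What is $\alpha^*$ for a given degree? How unlikely is a larger independent set? In this paper we answer the first question for all $d\ge200$, and the second in an explicit range of densities.

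Barbier, Krzakala, Zdeborov\'a and Zhang \cite{BKZZ} predicted that $\alpha^*$ is given by an explicit 1-RSB formula when $d\ge20$. Building on the interpolation bounds of \cite{FL,FLT,PT} and on the random walk interpolation of Salez \cite{Salez}, Lelarge and Oulamara \cite{LO} proved that this formula is an upper bound for every degree. Harangi \cite{Har} showed that it is not tight for $3\le d\le19$.

Ding, Sly and Sun \cite{DSS} proved the matching lower bound for $d\ge d_0$, together with constant order fluctuations. They encode clusters of independent sets by frozen configurations, which leads to a second moment problem in $81$ variables, and they do not give a value for $d_0$. For specific degrees $d\ge10$, the best lower bounds are those of Gerencs\'er and Harangi \cite{GH}, which stay below the 1-RSB value.

Variational formulas in infinite dimension are also available. One for the hard-core model on regular graphs is in \cite{CP}, and the M\'ezard--Parisi formula for Poisson diluted models was recently proved in \cite{OAI,Pan}. These results do not say when one step of symmetry breaking is enough.

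Our starting point is that the inequality $\PP(Y\ne0)\ge(\EE Y)^2/\EE Y^2$ does not require $Y\ge0$. We take for $Y$ a coefficient of
\[
\sum_{S\subset V}(-1)^{e(S)}(\lambda-1)^{|S|-e(S)},
\]
where $e(S)$ is the number of edges inside $S$. The degree of this function of $\lambda$ is at most the independence number, and its mean is governed exactly by the 1-RSB functional. Since it is a two-spin partition function, its second moment is an integral of low dimension. The integrand oscillates, and most of our work is the choice of a contour.

Signed sums have been linked to clusters before. Kroc, Sabharwal and Selman \cite{KSS} proposed an inclusion--exclusion partition function to estimate the number of clusters, and survey propagation was identified with belief propagation on an extended model in \cite{BZ,MMW}. We are not aware of an earlier second moment argument for such a sum.

We do not prove the whole conjecture of \cite{BKZZ}: the degrees $20\le d<200$ remain open. We also do not recover the constant order fluctuations of \cite{DSS}.

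\section{Model}

Fix $d$, put $k=d-1$, and let $Nd=2M$ be even. The multigraph $G_N$ on $V=\{1,\dots,N\}$ is drawn from the configuration model: every vertex has $d$ half-edges, and these are paired uniformly at random. We write $\ii(G)$ for the size of a largest independent set, a vertex with a loop being excluded.

We use two standard facts \cite{Wor}. First, $G_N$ is simple with probability bounded away from zero, and it is then uniform among simple $d$-regular graphs. Second, by Azuma's inequality \cite[Theorem 2.19]{Wor}, there is $c_d>0$ such that
\begin{equation}\label{azuma}
\PP\big(|\ii(G_N)-\EE\,\ii(G_N)|\ge\epsilon N\big)\le2e^{-c_d\epsilon^2N}.
\end{equation}

For $u>0$ and $\lambda>1$, the 1-RSB functional is
\[
\Phi(u,\lambda)=\log\big((1+u)^d+\lambda-1\big)-\frac d2\log\Big(1+2u+\frac{u^2}\lambda\Big).
\]
The function $\Phi(u,\lambda)-\alpha\log\lambda$ is the one denoted $\Phi^{(1)}(\beta,q,\alpha)$ in \cite{LO}, with $\beta=\lambda$ and $q=u/(1+u)$. Define
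\[
\Lambda(u)=u\big((1+u)^k-1\big),\qquad
\alpha(u)=\frac{u+du^2/(2\Lambda)}{1+2u+u^2/\Lambda},\qquad
\Sigma(u)=\Phi(u,\Lambda)-\alpha(u)\log\Lambda .
\]
At $\lambda=\Lambda(u)$, direct computation gives
\begin{equation}\label{stat}
(1+u)^d+\Lambda-1=\frac\Lambda u\Big(1+2u+\frac{u^2}\Lambda\Big),\qquad
\partial_u\Phi=0,\qquad\lambda\partial_\lambda\Phi=\alpha(u).
\end{equation}
In particular $\Sigma'=-\alpha'\log\Lambda$.

\section{Main Results}

\subsection{The Independence Ratio}

\begin{theorem}\label{thm1}
For every $d\ge200$, the ratio $\ii(G_N)/N$ converges in probability to
\[
\alpha^*=\min_{u>0,\ \lambda>1}\frac{\Phi(u,\lambda)}{\log\lambda}.
\]
The same holds for the uniform simple $d$-regular graph.
\end{theorem}

So for these degrees no further step of symmetry breaking improves the 1-RSB bound of \cite{LO}. Table \ref{tab} gives some values.

\begin{table}[h]
\centering
\begin{tabular}{|r|c|c|c|c|}
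\hline
$d$&200&500&1000&2000\\ \hline
previous lower bound&0.039010&0.019005&0.010771&0.006014\\ \hline
$\alpha^*$&0.040018&0.019307&0.010890&0.006061\\ \hline
\end{tabular}
\caption{Both rows are quoted from \cite{GH}, where the second appears as an upper bound.}\label{tab}
\end{table}

\subsection{The Upper Tail}

The cavity method interprets a negative value of $\Sigma$ as a large deviation rate \cite{Riv}. The next result confirms this. Its range is wide for large $d$, since $\alpha^*\sim2\log d/d$.

\begin{theorem}\label{thm2}
Let $d\ge200$ and $\alpha^*<\alpha<1/(2+\sqrt{2d-2})$. In the configuration model,
\[
\lim_{N\to\infty}\frac1N\log\PP\big(\ii(G_N)\ge\alpha N\big)=\min_{u>0,\ \lambda>1}\big\{\Phi(u,\lambda)-\alpha\log\lambda\big\}.
\]
\end{theorem}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

We begin with an outline. Section \ref{sec:par} locates the optimal $u$, and Section \ref{sec:up} proves the upper bounds by interpolation. Section \ref{sec:signed} introduces the signed partition function and states the one analytic estimate that we need, Proposition \ref{contour}. From it we obtain the two moments in Sections \ref{sec:first} and \ref{sec:second}, and the theorems in Section \ref{sec:end}. Proposition \ref{contour} is proved in Sections \ref{sec:path} and \ref{sec:tori}.

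From now on $d\ge200$. Every numerical claim reduces to evaluating elementary functions at a few stated points.

\subsection{The Parameters}\label{sec:par}

Write
\[
x=ku,\qquad\mu=\frac{x}{\sqrt\Lambda},\qquad A=\frac{\alpha}{1-2\alpha},\qquad\omega=1+\frac1k+2A,\qquad u_+=\frac1{\sqrt{2k}} .
\]
The definition of $\alpha=\alpha(u)$ is equivalent to
\begin{equation}\label{Aeq}
kA=x+\omega\mu^2/2 .
\end{equation}

\begin{lemma}\label{par}
There is $u_-\in(8.3/k,u_+)$ at which $\mu=5.77/x$. On $[u_-,u_+]$ we have
\[
x\ge8.3,\quad u\le0.0502,\quad ku^2\le\tfrac12,\quad\sqrt\Lambda\ge x^2/5.77,\quad A\le0.052,\quad\omega\le1.11 .
\]
On this interval $\alpha$ is strictly increasing, and $\Sigma$ is strictly decreasing with a zero $u_*$.
\end{lemma}

\begin{proof}
The ratio $\Lambda/x^4$ increases with $u$ for $8.3/k\le u\le u_+$. At $x=8.3$, $\Lambda$ decreases with $k$, and for $k=199$ it is less than $141.8<8.3^4/5.77^2$. At $u_+$ we have $x\ge9.97$ and $u=1/(2x)$, so
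\begin{equation}\label{top}
\log\Lambda\ge0.974x-\log(2x)>\max\big\{\log(x^4/5.77^2),\ x/2+1.2\big\}.
\end{equation}
This gives $u_-$ and the first four bounds. Thus $\mu\le0.696$, and (\ref{Aeq}) gives the other two.

With $m=u^2/\Lambda$ we have $A(1-km)=u+dm/2$ and $m'\ge-km$. Hence $(1-km)A'\ge1-\omega\mu^2/2>0$. So $\alpha$ increases and $\Sigma$ decreases.

It remains to check the signs of $\Sigma$ at the end points. By (\ref{stat}), with $q=u/(1+u)$,
\[
\Phi(u,\Lambda)=\log(1+u)-\log\Big(1+\frac u\Lambda\Big)-\frac{k-1}2\log\Big(1-\Big(1-\frac1\Lambda\Big)q^2\Big).
\]
Using $(1+2u)/(1+u)^2=1-q^2$ and $xu\le1/2$, we get
\[
1+\frac x2-\frac{x/2+1.11}\Lambda\le\frac{1+2u}u\,\Phi\le1.11+\frac x2,\qquad
1\le\frac{1+2u}u\,\alpha\le1+0.5026\frac{\mu^2}x .
\]
With (\ref{top}), this shows $\Sigma(u_+)<0$. At $u_-$ we have $\Lambda=x^4/5.77^2$, so
\[
\frac{1+2u}u\,\Sigma\ge1+\frac x2-\frac{x/2+1.11}\Lambda-\Big(1+0.5026\frac{5.77^2}{x^3}\Big)\log\Lambda .
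\]
The right side exceeds $0.008$ at $x=8.3$. For $x\ge8.3$ its derivative is at least $1/2-4.12/x>0$.
\end{proof}

\subsection{The Upper Bound by Interpolation}\label{sec:up}

The following is the interpolation of \cite{Salez,LO}, applied to an exponential moment.

\begin{proposition}\label{upper}
For $u>0$ and $\lambda>1$, we have $\EE\lambda^{\ii(G_N)}\le\exp(N\Phi(u,\lambda)+o(N))$.
\end{proposition}

\begin{proof}
Put $q=u/(1+u)$ and $c=1-1/\lambda$. Attach $m$ edges and $s$ sites to distinct, uniformly chosen half-edges. Each site is active with probability $q$, independently, and an active site forbids its vertex. Let $F(m,s)=\log\EE\lambda^{\ii}$ for this structure.

Call a vertex frozen if it lies in every maximum independent set. A new edge lowers $\ii$ by one if both its ends are frozen, and otherwise leaves it unchanged. Likewise, a new active site lowers $\ii$ exactly when its vertex is frozen. Let $r$ be the fraction of the $n=2M-2m-s$ free half-edges that sit at frozen vertices, and let $\langle\cdot\rangle$ be the average tilted by $\lambda^{\ii}$. Then
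\begin{align*}
F(m+1,s)-F(m,s)&=\log(1-c\langle r^2\rangle)+O(1/n),\\
F(m,s+1)-F(m,s)&=\log(1-cq\langle r\rangle).
\end{align*}
Since $(1-c\langle r^2\rangle)(1-cq^2)\le(1-cq\langle r\rangle)^2$, half the first increment minus the second is at most $-\frac12\log(1-cq^2)+O(1/n)$.

Let $n_0=\lceil N^{2/3}\rceil$ and start from $(m,s)=(0,2M-2n_0)$. At each step remove a site, and with probability $1/2$ add an edge. Then $2m+s$ is a simple random walk. Stop when $s=0$ or when this walk has moved by $n_0$. The second event has probability $o(1)$. As $F$ has bounded increments, summing along the stopped walk gives
\[
F(M,0)\le F(0,2M)-M\log(1-cq^2)+o(N).
\]
Finally $F(0,2M)=N\log(1+(\lambda-1)(1-q)^d)$.
\end{proof}

\subsection{A Signed Partition Function}\label{sec:signed}

For complex $\lambda$ with $|\lambda|>1$, put $w=\lambda-1$ and $c=1-1/\lambda$, and take the principal branch of $\sqrt c$. Define
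\[
Z_G(\lambda)=\sum_{S\subset V}(-1)^{e(S)}w^{|S|-e(S)}=\sum_{j\in\mathbb Z}Y_j\lambda^j ,
\]
where the last sum is the Laurent expansion in $|\lambda|>1$. The $Y_j$ are real. Deleting one end of each edge inside $S$ leaves an independent set, so $|S|-e(S)\le\ii(G)$. Hence
\begin{equation}\label{key}
Y_j\ne0\quad\Longrightarrow\quad\ii(G)\ge j .
\end{equation}

Fix $u\in[u_*,u_+]$, and write $\Lambda,\alpha,\Sigma$ for the values at $u$. Thus $\Sigma\le0$. For $b\in\C$ and real $T\ge|b|^2$, put
\begin{align*}
\psi&=T^d+2\Re(wb^d)+|w|^2,\\
Q&=T^2-2\Re\big(c(T-b)^2\big)+|c|^2(T-2\Re b+1)^2,\\
\Psi(T,b,\lambda)&=\log\psi-\frac d2\log Q-2\alpha\log|\lambda| .
\end{align*}
Note that $\psi\ge(|b|^d-|w|)^2\ge0$, and we allow $\Psi=-\infty$. Two real points matter:
\[
\mathsf P_1=(1+u,\,1,\,\sqrt\Lambda),\qquad\mathsf P_2=((1+u)^2,\,1+u,\,\Lambda).
\]
They correspond to identical and to independent replicas, and $\Psi(\mathsf P_1)=\Sigma$, $\Psi(\mathsf P_2)=2\Sigma$.

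\begin{proposition}[The contour]\label{contour}
There is a continuous path of real points $(T,b,L)$, with $b\ge1$, $T\ge b^2$ and $L>1$, which joins $\mathsf P_1$ to $\mathsf P_2$ and has the following properties.
\begin{enumerate}
\item[(a)] $\Psi\le\Sigma$ along the path.
\item[(b)] For each point of the path and all $\varphi,\vartheta$, we have $Q>0$ at $(T,be^{i\varphi},Le^{i\vartheta})$, and $\Psi(T,be^{i\varphi},Le^{i\vartheta})\le\Psi(T,b,L)$.
\item[(c)] $Q>0$ and $\Psi(1+u,b,\lambda)\le\Sigma$ whenever $|b|\le1$ and $|\lambda|=\sqrt\Lambda$.
\item[(d)] At $((1+u)^2,1+u,L)$ with $L$ close to $\Lambda$, the inequality in (b) holds with a gap at least $c'(1-\cos\varphi)$, for some $c'>0$.
\end{enumerate}
\end{proposition}

\subsection{The First Moment}\label{sec:first}

The function $Z_G$ is a partition function with spins $\sigma\in\{0,1\}$, vertex weights $w^\sigma$ and edge matrix
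\[
W=\begin{pmatrix}1&1\\1&-1/w\end{pmatrix}=BB^{\mathsf T},\qquad B=\begin{pmatrix}1&0\\1&i/\sqrt c\end{pmatrix}.
\]
Let $g=B\xi$, where $\xi$ is a standard real Gaussian vector. Wick's formula is a sum over pairings, so it gives
\begin{equation}\label{wick}
\EE Z_{G_N}(\lambda)=\frac{\EE\,(g_0^d+wg_1^d)^N}{(2M-1)!!}.
\end{equation}

Let $R_\theta$ be the rotation by $\theta$, and let $\uu,\vv$ be the columns of $BR_\theta$. These make sense for complex $\theta$. The linear forms $e_\pm(g)=g_0\pm\sqrt c\,(g_1-g_0)$ satisfy
\begin{equation}\label{null}
e_\pm(\uu)=e^{\pm i\theta},\qquad e_\pm(\vv)=\pm ie^{\pm i\theta}.
\end{equation}
We put $\zeta=e^{2i\theta}$. If $\uu$ is proportional to $(b,1)$, then
\begin{equation}\label{mob}
\zeta=\frac{b-\sqrt c\,(b-1)}{b+\sqrt c\,(b-1)}.
\end{equation}
For $|\lambda|$ close to $\Lambda$, the circle $|b|=1+u$ separates the zero of this map from its pole.

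\begin{lemma}\label{first}
There are integers $j_N=\alpha N+o(N)$ with $|\EE Y_{j_N}|\ge\exp(N\Sigma-o(N))$.
\end{lemma}

\begin{proof}
Write $\xi$ in polar coordinates in (\ref{wick}). The radius contributes $C_N=2^MM!/(2M-1)!!=e^{O(\log N)}$. The angular integrand is a Laurent polynomial in $\zeta$, because $Nd$ is even. The change of variable (\ref{mob}) gives
\[
\EE Z_{G_N}(\lambda)=\frac{C_N}{2\pi i}\oint_{|b|=1+u}\frac{(b^d+w)^N}{Q_1(b)^{M+1}}\,2\sqrt c\,\dd b,\qquad Q_1(b)=b^2-c(b-1)^2 .
\]
When $T=|b|^2$ we have $\psi=|\bar b^d+w|^2$ and $Q=|Q_1(\bar b)|^2$. So Proposition \ref{contour}(d) bounds the integrand, and Cauchy's estimate gives, for $L$ close to $\Lambda$ and all $j$,
\[
|\EE Y_j|\le e^{N\Phi(u,L)+O(\log N)}L^{-j}.
\]
For $\lambda=\Lambda$, the point $b=1+u$ is a saddle point by (\ref{stat}). By (d) it is nondegenerate, and it is the unique maximum of the modulus on the circle. Laplace's method gives
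\[
\sum_j\EE Y_j\,\Lambda^j=\EE Z_{G_N}(\Lambda)=e^{N\Phi(u,\Lambda)+O(\log N)}.
\]
Recall that $\lambda\partial_\lambda\Phi=\alpha$ at $\Lambda$. Taking $L$ slightly above or below $\Lambda$, we see that for each $\epsilon>0$ the terms with $|j-\alpha N|\ge\epsilon N$ make up an exponentially small part of this sum. One of the other terms is therefore at least $e^{N\Phi(u,\Lambda)-o(N)}$.
\end{proof}

\subsection{The Second Moment}\label{sec:second}

\begin{lemma}\label{second}
If $j=\alpha N+o(N)$, then $\EE Y_j^2\le\exp(N\Sigma+o(N))$.
\end{lemma}

\begin{proof}
\textbf{An integral formula.} We use primes for the quantities attached to a second parameter $\lambda'$. The product $Z_G(\lambda)Z_G(\lambda')$ has edge matrix $W\otimes W'$. So the analogue of (\ref{wick}) holds with $g=B\Xi B'^{\mathsf T}$, where $\Xi$ is a $2\times2$ matrix of independent standard Gaussians. By the singular value decomposition and rotation invariance, we may write
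\[
\Xi=\frac{\|\Xi\|}{\sqrt{1+\tau^2}}\,R_\theta\begin{pmatrix}1&0\\0&\tau\end{pmatrix}R_{\theta'}^{\mathsf T}.
\]
Here the Frobenius norm $\|\Xi\|$, the ratio $\tau\in[-1,1]$ and the uniform angles $\theta,\theta'$ are independent. Put $a_l=\sum_\sigma w^\sigma\uu_\sigma^{d-l}\vv_\sigma^l$. Extracting coefficients, we obtain
\begin{equation}\label{double}
\EE Y_j^2=C_N'\,\EE_\tau\int_{\mathcal C}\int_{\mathcal C}\frac{\big(\sum_l\binom dl\tau^la_la_l'\big)^N}{(1+\tau^2)^M(\lambda\lambda')^j}\;\Omega\,\Omega',\qquad
\Omega=\frac{\dd\zeta\,\dd\lambda}{(2\pi i)^2\zeta\lambda},
\end{equation}
where $C'_N=e^{O(\log N)}$ and $\mathcal C$ is the torus $\{|\zeta|=1,\ |\lambda|=\Lambda\}$.

The integrand is holomorphic on $\mathcal D\times\mathcal D$, where $\mathcal D=\{\zeta\ne0,\ |\lambda|>1\}$. So for each $\tau$ we may replace $\mathcal C$ by any smooth cycle homologous to it in $\mathcal D$. For $\tau\in[0,1]$ define
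\[
\mathcal H(\tau,\zeta,\lambda)=(1+\tau^2)^{-d/2}|\lambda|^{-2\alpha}\sum_l\binom dl\tau^l|a_l|^2 .
\]
By the Cauchy--Schwarz inequality in $l$, the double integral in (\ref{double}) has modulus at most $e^{o(N)}\max_{\mathcal C}\mathcal H(|\tau|,\cdot)^N$. It is therefore enough to prove the following claim.

\emph{For each $\epsilon>0$ there are finitely many cycles homologous to $\mathcal C$ such that, for every $\tau\in[0,1]$, $\mathcal H(\tau,\cdot)\le e^{\Sigma+\epsilon}$ on one of them.}

\textbf{Relation with $\Psi$.} To a point $(T,b,\lambda)$ with $Q>0$ we attach the positive semidefinite matrix
\[
g=\begin{pmatrix}T&\bar b\\b&1\end{pmatrix}.
\]
View $e_\pm$ as row vectors, and put $g_{++}=e_+ge_+^*$, $g_{+-}=e_+ge_-^*$ and $g_{--}=e_-ge_-^*$. Expanding shows that $2Q=g_{++}g_{--}+|g_{+-}|^2$. As $|g_{+-}|^2\le g_{++}g_{--}$, both $g_{++}$ and $g_{--}$ are positive. Define $\tau\in[0,1]$ and, when $\tau<1$, also $\zeta$ by
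\[
\frac{1-\tau}{1+\tau}=\frac{|g_{+-}|}{\sqrt{g_{++}g_{--}}},\qquad
\zeta=\sqrt{\frac{g_{++}}{g_{--}}}\,\frac{g_{+-}}{|g_{+-}|}.
\]
By (\ref{null}), $g=\varrho(\uu\uu^*+\tau\vv\vv^*)$ for some $\varrho>0$. Then $Q=\varrho^2(1+\tau^2)$ and
\[
\psi=\sum_{\sigma,\sigma'}w^\sigma\bar w^{\sigma'}g_{\sigma\sigma'}^d=\varrho^d\sum_l\binom dl\tau^l|a_l|^2 .
\]
Hence $\mathcal H(\tau,\zeta,\lambda)=e^{\Psi(T,b,\lambda)}$.

\textbf{The cycles.} Glue the set in Proposition \ref{contour}(c) to the family of tori in (b). This gives a continuous map from a solid torus $\mathbb S$ into $\{Q>0,\ \Psi\le\Sigma\}$, and $\partial\mathbb S$ is mapped to the torus through $\mathsf P_2$. On $\mathbb S$ the function $\tau$ is continuous. The pair $(\zeta,\lambda)$ is continuous on $\{\tau<1\}$ and stays in a compact subset of $\mathcal D$.

On $\partial\mathbb S$ the matrix $g$ has rank one. There $\tau=0$, and $\zeta$ is given by (\ref{mob}) with $\bar b$ in place of $b$. So $(\zeta,\lambda)$ maps $\partial\mathbb S$, suitably oriented, to a cycle homologous to $\mathcal C$.

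Fix $\tau_0\in(0,1)$. Take a smooth uniform approximation $\tilde\tau$ of $\tau$, and a regular value $\tau_1$ of $\tilde\tau$ close to $\tau_0$. The region $\{\tilde\tau\le\tau_1\}$ lies in $\{\tau<1\}$, and its boundary consists of $\partial\mathbb S$ and the surface $\{\tilde\tau=\tau_1\}$. The image of this surface under $(\zeta,\lambda)$ is thus homologous to $\mathcal C$. On the surface, $\tau$ is as close to $\tau_0$ as we wish and $\mathcal H(\tau,\zeta,\lambda)\le e^\Sigma$.

Now smooth the image cycle, and let $\tau_0$ run through a fine finite grid. Since $\mathcal H$ is uniformly continuous on compact sets, the claim follows.
\end{proof}

\subsection{Conclusion}\label{sec:end}

By (\ref{key}) and Lemmas \ref{first} and \ref{second}, for every $u\in[u_*,u_+]$,
\begin{equation}\label{lower}
\PP\big(\ii(G_N)\ge\alpha(u)N-o(N)\big)\ge\frac{(\EE Y_{j_N})^2}{\EE Y_{j_N}^2}\ge e^{N\Sigma(u)-o(N)} .
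\end{equation}

Take $u=u_*$. The right side is then $e^{-o(N)}$, so (\ref{azuma}) gives $\liminf\EE\,\ii(G_N)/N\ge\alpha(u_*)$. By Proposition \ref{upper} and Jensen's inequality, $\limsup\EE\,\ii(G_N)/N\le\Phi(u,\lambda)/\log\lambda$ for all $u,\lambda$. This ratio equals $\alpha(u_*)$ at $(u_*,\Lambda(u_*))$. With (\ref{azuma}), Theorem \ref{thm1} follows.

In Theorem \ref{thm2} we have $\alpha=\alpha(u)$ for some $u\in(u_*,u_+)$, because $\alpha(u_+)\ge u_+/(1+2u_+)$. Apply (\ref{lower}) at $u'>u$ and let $u'\downarrow u$. This bounds the lower limit from below by $\Sigma(u)$. By Markov's inequality and Proposition \ref{upper}, the upper limit is at most $\Phi(u'',\lambda)-\alpha\log\lambda$ for all $u'',\lambda$. This equals $\Sigma(u)$ at $(u,\Lambda(u))$. \qed

\section{The Real Path}\label{sec:path}

We now build the path and prove Proposition \ref{contour}(a). The path has three arcs. The middle one consists of survey propagation fixed points for a pair of replicas. The other two descend to it from $\mathsf P_1$ and from $\mathsf P_2$.

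\subsection{Coordinates}

At a real point $(T,b,L)$ put
\begin{gather*}
\eps=b-1,\qquad z=T-2b+1,\qquad h=\sum_{j<k}b^j,\qquad D=T^k-2b^k+1,\\
y=L^2Q/\psi,\qquad\sigma=(\eps^2+2\eps z)/L,\qquad\mm=(1,\eps,\eps,z),\qquad\mm'=(D,L\eps h,L\eps h,L^2).
\end{gather*}
Let $\langle\cdot,\cdot\rangle$ be the bilinear form with matrix $\big(\begin{smallmatrix}1&1\\1&1/L\end{smallmatrix}\big)^{\otimes2}$. This matrix maps $\mm$ to $(T,\nu_1,\nu_1,\nu_2)$, where $\nu_1=b+(T-b)/L$ and $\nu_2=1+2\eps/L+z/L^2$. One checks that
\[
Q=\langle\mm,\mm\rangle=1+4\eps+2z+2\eps^2+2\sigma+z^2/L^2\ge\nu_2,\qquad\psi=\langle\mm',\mm\rangle .
\]
Along any curve with $L$ fixed,
\begin{equation}\label{grad}
\dot\Psi=d\Big(\frac{\langle\mm',\dot\mm\rangle}\psi-\frac{\langle\mm,\dot\mm\rangle}Q\Big).
\end{equation}
Moreover $L\partial_L\Psi=2(\hat\alpha-\alpha)$, where
\[
\hat\alpha=\frac{L(b^d+L-1)}\psi+\frac d2\cdot\frac{\sigma+z^2/L^2}Q .
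\]

We also use
\[
t=k\log b,\quad\eta=\frac\eps b,\quad s=\frac T{b^2}-1,\quad X=ks,\quad S(s)=\frac{(1+s)^k-1}s,\quad H=\frac{1-e^{-t}}\eta .
\]
Then $z=b^2(s+\eta^2)\ge X/k$, and
\begin{equation}\label{DS}
D-zh^2=b^{2k}s\,\big(S(s)-H^2\big).
\end{equation}
Finally, we need four elementary functions:
\[
\ell(t)=\log\frac{e^t-1}t,\qquad p(t)=\frac1{1-e^{-t}},\qquad n(t)=\frac2t-\frac2{e^t-1},\qquad J(t)=\frac{t^2}{e^t-1}.
\]
On $(0,\infty)$, the function $\ell'=p-1/t=1-n/2$ is increasing and concave, with values in $(1/2,1)$.

\begin{lemma}\label{Xlow}
If $b\le1+u$, then $H\ge1/u$. If in addition $s>0$ and $S(s)\ge H^2$, then $X\ge1.25$ and
\[
\begin{array}{c|ccccccc}
t\le&1&3.25&3.5&3.75&4&5&6\\\hline
X\ge&6&4.3&4.16&4&3.85&3.28&2.79
\end{array}
\]
\end{lemma}

\begin{proof}
The function $H=\sum_{j<k}b^{-j}$ decreases with $b$. At $b=1+u$ it is at least $1/u$, because $u(1+u)^{k-1}>1$. Now $ke^{\ell(X)}\ge S(s)\ge u^{-2}\ge2k$, which gives $X\ge1.25$. Since $\eta\le t/k$, we also have $\ell(X)\ge\log199-2\log(tp(t))$. This gives the table.
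\end{proof}

We say that a real point is of \emph{type I} if
\begin{equation}\label{typeI}
\begin{gathered}
b\le1+u,\qquad s>0,\qquad S(s)\ge H^2,\qquad y=z\le0.06,\qquad L\ge\sqrt\Lambda,\\
zh\le L,\qquad\text{and}\qquad zh\le0.91L\ \text{ if }\ t\le0.5 .
\end{gathered}
\end{equation}
We call it a \emph{fixed point} if $s>0$, $S(s)=H^2$ and $zh=L$. At a fixed point $\mm'=D\mm$. Hence $y=z$, and the derivative (\ref{grad}) vanishes.

\subsection{The First Arc}

\begin{lemma}\label{arc1}
There is an arc of type I points, with $L=\sqrt\Lambda$, that joins $\mathsf P_1$ to a fixed point and along which $\Psi$ decreases.
\end{lemma}

\begin{proof}
At $\mathsf P_1$ we have $y=z=u$ and $zh=x<L$. We follow the curve $\{y=z\}$ with $b$ increasing, as long as $s>0$, $z\le u$ and $zh<L$. This curve is a level set of $f=\log(z\psi/Q)$. It is a graph over $b$, because $\partial_Tf\ge1/z-2\nu_2/Q>0$.

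On the curve, $0=\langle z\mm'-L^2\mm,\mm\rangle$, that is,
\begin{equation}\label{onS}
T(zD-L^2)=2\nu_1\eps L(L-zh).
\end{equation}
So $zD\ge L^2\ge z^2h^2$, and (\ref{DS}) gives $S(s)\ge H^2$. Also $\eps(b^k-1)\le zh<\Lambda$, so $\eps<u$. By Lemma \ref{Xlow}, $kz\ge X\ge1.25$.

Let $\partial=T\partial_T+b\partial_b$. We have $\partial\psi=d(\psi-w^2)$ and $\partial Q=2Q-2c^2z$. On the curve, $w^2/\psi=c^2z/Q\le z$. It follows that $\partial\Psi=0$, and that
\[
\partial f=k-\frac1z-(k-1)\frac{w^2}\psi\ge k(1-z)-\frac1z>0 .
\]
The last inequality shows that $T/b=2-(1-z)/b$ decreases along the curve. Hence $z$ decreases too. Since $\partial\Psi=0$, we have $\dd\Psi=T\partial_T\Psi\,\dd\log(T/b)$. By (\ref{grad}) and (\ref{onS}),
\[
\partial_T\Psi=\frac d{L^2Q}\big(zD-L^2+2\eps(zh-L)\big)=\frac{2d\,\eps wb}{TL^2Q}(L-zh)\ge0 .
\]
So $\Psi$ decreases.

The curve keeps $X\ge1.25$, $z\le u$ and $\eps<u$, so it must reach $zh=L$. By (\ref{onS}) and (\ref{DS}), this end point is a fixed point. For $t\le0.5$ we have $zh/L\le\mu e^{\ell(t)}\le0.91$, which is the last condition in (\ref{typeI}).
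\end{proof}

\subsection{The Last Arc}

\begin{lemma}\label{arc3}
There is an arc, with $L=\Lambda$ and $b\le1+u$, that joins $\mathsf P_2$ to a fixed point and along which $\Psi$ decreases. On this arc,
\begin{equation}\label{typeII}
b^2\le T\le(1+u)^2,\qquad t\ge3.3,\qquad L/h\le y\le\min\{z,\ 1.115L/h\}.
\end{equation}
\end{lemma}

\begin{proof}
We follow the curve $D=\Lambda h$, that is $T^k=2b^k-1+\Lambda h$, with $b$ decreasing from $1+u$. On this curve
\[
T^k-b^{2k}=h\big(\Lambda-\eps(b^k-1)\big).
\]
So it starts at $\mathsf P_2$, and $s>0$ afterwards. Let primes denote derivatives in $b$. As $(k-1)/(2b)\le h'/h\le k$, we have $T'\ge0.49$. In particular $z\le T-1\le2.051u\le0.103$.

At $\mathsf P_2$ we have $z=u^2$, $zh=\Lambda$ and $T'-2b=-uH(H+k)/k\le-1$. Hence
\[
(\log zh)'\le\frac{2u-1+ku^2}{u^2}<0 ,
\]
and $zh>\Lambda$ just below $b=1+u$. While $zh\ge\Lambda$, we have $e^{\ell(t)}\ge h/k\ge\Lambda/(2.051x)\ge8.3$, so $t\ge3.3$. Therefore $zh$ returns to the value $\Lambda$. We stop the arc at the first such point, which is a fixed point by (\ref{DS}).

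On the arc, $\mm'=D(\mm-(0,0,0,\kappa))$ with $\kappa=z-L/h\in[0,z]$. So $\psi=D(Q-\kappa\nu_2)$ and $y=(L/h)\,Q/(Q-\kappa\nu_2)$. This gives the bounds on $y$, because $\nu_2\le Q$ and $z\le0.103$. By (\ref{grad}),
\[
\Psi'=\frac{d\,\kappa\nu_2}{2(Q-\kappa\nu_2)}\Big(\frac{Q'}Q-\frac{2\nu_2'}{\nu_2}\Big).
\]
Formula (\ref{expand}) below shows that $Q'\ge2T'$ and $Q\le1.3$. On the other hand $\nu_2'\le2/L+T'/L^2$, with $L>142$. So $\Psi'\ge0$, and $\Psi$ decreases as $b$ decreases.
\end{proof}

\subsection{The Curve of Fixed Points}

The function $S$ increases from $S(0)=k$. So for each $b\in(1,1+u]$ there is exactly one fixed point. We parametrize these points by $t$, and primes now denote derivatives in $t$.

We have $S(u_-)=k^2/\mu(u_-)^2>H^2$. Hence $s<u_-$ and $z\le0.06$ on this curve. Put $\gamma=k^{-1}\,\dd\log S/\dd s$. Differentiating $S=H^2$ gives
\begin{equation}\label{Xp}
-\gamma X'=\frac2{k\eps}-\frac2{e^t-1}\in[0,n(t)].
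\end{equation}
We also have
\begin{equation}\label{gam}
\frac{\ell'(X)-1/k}{1+X/k}\le\gamma\le\ell'(X).
\end{equation}
The lower bound follows from $(1+s)^k\le e^X$. The upper bound says that $((1+s)^k-1)/(e^{ks}-1)$ decreases in $s$, which holds because the ratio of the derivatives decreases.

Let $\gamma_0(X)=(\ell'(X)-1/199)/(1+X/199)$. This function increases on $[1,10]$. For $X\ge10$ we have $\gamma\ge0.85$, because $s\le0.0502$. Therefore $\gamma\ge\gamma_0(X_0)$ whenever $X\ge X_0$ and $X_0\in[1.25,6]$. In particular $\gamma\ge0.59$.

Next, $L=zh$ increases with $t$. Indeed $(\log h)'\ge(k-1)/(2k)>0.49$. On the other hand,
\[
-(\log z)'\le-\frac{X'}X\le\frac{\min\{1,2/t\}}{0.59X}<0.46
\]
by Lemma \ref{Xlow}.

The middle arc is the part of this curve between the ends of the other two arcs. On it $\sqrt\Lambda\le L\le\Lambda$. Also $t>0.5$, because this holds at the end of the first arc. So its points are of type I. Along it, $\Psi'=2(\hat\alpha-\alpha)(\log L)'$.

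We now compute the sign of $\alpha-\hat\alpha$. At a fixed point $\psi=DQ$ and $L/D=1/h$, so
\begin{align*}
\hat\alpha Q&=z+b\eps+\eps/h+\tfrac d2(\sigma+h^{-2}),\\
(1-2\hat\alpha)Q&=1+2\eps-2\eps/h-(k-1)\sigma-kh^{-2}.
\end{align*}
Define $\Mcal=kQ(\alpha-\hat\alpha)/(b^2(1-2\alpha))$, and put
\[
a=k\eta\le t,\qquad\hat J=\frac{a^2}{e^t-1},\qquad\tilde X=X+\frac{a^2}k .
\]
Substituting, and using (\ref{Aeq}), we get
\begin{equation}\label{margin}
\Mcal=x-X-a-(1+A)\frac{a^2}k-\Big(\omega+\frac1k\Big)\hat J-\Big(\omega-\frac{2A}k\Big)\frac{a\hat J}{2b\tilde X}-\frac\omega2\Big(\frac{\hat J^2}{a^2}-\mu^2\Big).
\end{equation}

\begin{lemma}\label{small}
$\Mcal>0$ for $t\le3.25$.
\end{lemma}

\begin{proof}
The quantity $\hat\alpha$ does not depend on $u$, and $\alpha(u)$ is increasing. So we may take $u=u_-$, where $\mu=5.77/x$. Suppose that $\Mcal\le0$. We have $\hat J\le J(a)$ and $X\ge4.3$, so (\ref{margin}) gives
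\begin{equation}\label{Del}
x-X\le a+\frac{1.052a^2}{199}+\omega\Big(\mathcal J(a)-\frac{\mu^2}2\Big),\qquad
\mathcal J=1.0051J+\frac{aJ}{8.6}+\frac{J^2}{2a^2}.
\end{equation}
The function $J+J^2/(2a^2)$ has a single maximum, near $a=1.15$, with value below $0.76$. Also $aJ$ increases on $[0,2]$. Hence $\mathcal J\le0.91$ on $[0,2]$. For $a\ge2$, $\mathcal J$ is decreasing. With $\omega\le1.11$, (\ref{Del}) yields
\[
x-X\le\Delta(x):=a+R+\frac{1.11\cdot5.77^2}2\Big(\frac1{8.3^2}-\frac1{x^2}\Big),
\]
where $R$ is given by
\[
\begin{array}{c|cccccc}
a\in&[0,2]&[2,2.5]&[2.5,2.8]&[2.8,3]&[3,3.15]&[3.15,3.25]\\\hline
R&0.77&0.68&0.61&0.55&0.51&0.48
\end{array}
\]

On the other hand, $S(u)=k^2/\mu^2$ and $S(s)=H^2$. The upper bound in (\ref{gam}) gives
\[
\ell(x)-\ell(X)\ge2\log\frac a{1-e^{-t}}+2\log\frac x{5.77}\ge2\log(ap(a))+2\log\frac x{5.77}-0.004 .
\]
In the last step we used $t-a\le a^2/(2k(1-\eta))$ and $J\le0.65$. Combining the two estimates,
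\begin{equation}\label{contra}
2\log(ap(a))+\ell(x-\Delta(x))-\ell(x)+2\log\frac x{5.77}-0.004\le0 .
\end{equation}

We show that this is false. Since $\Delta\le4$, the derivative in $x$ of the left side is at least
\[
\frac1x\Big(2-\frac\Delta{x-\Delta}-1.11\mu^2\Big)>0 .
\]
So we may take $x=8.3$, where $\Delta=a+R$. On each interval of the table, the left side is then concave in $a$. Indeed its second derivative is $\ell''(8.3-a-R)-2\ell''(a)$, and $8.3-a-R>a$. At the twelve end points it is at least $0.015$. This contradicts (\ref{contra}).
\end{proof}

\begin{lemma}\label{large}
$\Mcal'<0$ for $t\ge3.25$.
\end{lemma}

\begin{proof}
We have $a'=1-\eta$, so the derivative of $a+(1+A)a^2/k$ is at least $1$. Also $(\log a)'=1/(k\eps)\ge1/t-1/(2k)$. By (\ref{Xp}) and $\gamma\le1$, we have $-X'\ge1/(k\eps)\ge2\eps$, so $\tilde X'\le0$. Differentiating (\ref{margin}), we find for $t\in[t_1,t_2]$ and $X\ge X_0$,
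\begin{multline*}
\Mcal'+1\le\frac{n(t_1)}{\gamma_0(X_0)}+1.12\,J(t_1)\Big[p(t_2)-\frac2{t_2}+0.006+\frac{J(t_1)}{t_1^2}\\
+\frac{t_1}{2X_0}\Big(p(t_2)-\frac3{t_2}+0.013\Big)\Big].
\end{multline*}
Here we used that $n$, $J$ and $tJ$ decrease for $t\ge3$, while $p-1/t$ increases. With $X_0$ from Lemma \ref{Xlow}, the right side is bounded as follows.
\[
\begin{array}{c|ccccc}
[t_1,t_2]&[3.25,3.5]&[3.5,4]&[4,5]&[5,6]&[6,\infty)\\\hline
X_0&4.16&3.85&3.28&2.79&1.25\\
\text{bound}&0.99&0.98&0.95&0.78&0.90
\end{array}
\]
All these bounds are less than $1$.
\end{proof}

By Lemmas \ref{small} and \ref{large}, $\Mcal$ changes sign at most once, from positive to negative. So the maximum of $\Psi$ on the middle arc is attained at an end point. By Lemmas \ref{arc1} and \ref{arc3}, it is at most $\max\{\Sigma,2\Sigma\}=\Sigma$. This proves Proposition \ref{contour}(a). \qed

\section{The Complex Directions}\label{sec:tori}

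It remains to prove parts (b), (c) and (d) of Proposition \ref{contour}. Let $U=T-1$, $\eps=b-1\in\C$ and $|\lambda|=L$. Using $|w|^2=L^2-1-2\Re w$, we can rewrite $\psi$ and $Q$ as
\begin{equation}\label{expand}
\begin{aligned}
\psi&=T^d+L^2-1+2\Re\big(w(b^d-1)\big),\\
Q&=1+2U+\frac{U^2}{L^2}+\frac2{L^2}\Big(2U\Re(w\eps)+|w|^2|\eps|^2-\Re(w\eps^2)\Big).
\end{aligned}
\end{equation}
Fix a real point $(T,b_0,L)$. The index $0$ denotes values at this point, and $y,z,h,t,X$ always refer to it. Put
\[
\Lcal=\frac{2y}d\Re\big(w(b^d-1)\big)-2U\Re(w\eps)+\Re(w\eps^2)-|w|^2|\eps|^2 .
\]
By (\ref{expand}),
\begin{equation}\label{bern}
\frac\psi{\psi_0}=1+\frac d2\Big(\frac Q{Q_0}-1\Big)+\frac{d\,(\Lcal-\Lcal_0)}{L^2Q_0}.
\end{equation}
If $\Lcal\le\Lcal_0$, then $Q>0$ because $\psi\ge0$. Bernoulli's inequality then gives $\psi/\psi_0\le(Q/Q_0)^{d/2}$, that is, $\Psi\le\Psi_0$.

\subsection{The Disc}

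At $\mathsf P_1$ we have $y=U=u$ and $\Lcal_0=0$. For $|b|\le1$ we have $|b^d-1-d\eps|\le\binom d2|\eps|^2$. Hence
\[
\Lcal\le|w||\eps|^2(x+1-|w|)\le0,
\]
because $|w|\ge\sqrt\Lambda-1\ge x+1$. This proves (c).

\subsection{A Criterion for the Tori}

Let $b=b_0e^{i\varphi}$ with $|\varphi|\le\pi$, and put
\begin{gather*}
\delta=2b_0(1-\cos\varphi)=|\eps|^2-\eps_0^2,\qquad r=z+\eps_0,\\
F=\frac{2y}d\,b_0^d,\qquad K=\frac{2y}d+2z\eps_0+\eps_0^2,\qquad\rho=\frac{d\,y\,b_0^k}L .
\end{gather*}
Since $U=z+2\eps_0$, we have $\Lcal=\Re(wV)-(L^2-1)|\eps|^2$, where
\begin{align}
V&=\frac{2y}d(b^d-1)-2z\eps-\eps^2-2\eps\delta\label{V1}\\
&=Fe^{id\varphi}-K-2ir\Im b+(1+r-\eps)\delta .\label{V2}
\end{align}
At all points of the path, $b_0\le1.051$ and $r\le0.111$. So $|1+r-\eps|\le3.2$.

\begin{lemma}\label{crit}
Suppose that $|V|\le V_0+C\delta$ for all $\varphi$, and that $C+\rho<L$. Then the inequality in (b) holds at $(T,b_0,L)$, with a gap at least $c'\delta$ for some $c'>0$.
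\end{lemma}

\begin{proof}
We have $1-\cos d\varphi\le d^2(1-\cos\varphi)$ and $\Re(1+r-\eps)\ge1$. So (\ref{V2}) gives $\Re V\ge V_0-(L\rho-1)\delta$. Since $\Re(wV)\le L|V|-\Re V$, we obtain
\[
\Lcal-\Lcal_0\le-L(L-C-\rho)\delta .
\]
Now apply (\ref{bern}).
\end{proof}

At a point of type I we have $d\eps_0\le1.031t$. Hence
\begin{equation}\label{rho}
\rho=\frac{zh}L\,d\eps_0\,p(t)\le1.031\,\frac{zh}L\,t\,p(t).
\end{equation}

\subsection{Points of Type I with $t\le3.75$}

Here $y=z$, so (\ref{V1}) reads
\[
V=\eps^2(P-1)-2\eps\delta,\qquad P=\sum_{j<k}\pi_je^{ij\varphi},\qquad\pi_j=\frac{2z}d(k-j)b_0^j .
\]

\begin{lemma}\label{poinc}
At these points, $|P-1|\le P_0-1$.
\end{lemma}

\begin{proof}
Let $f(j)=|1-e^{ij\varphi}|^2$. Summing $f(j)\le2f(l)+2f(j-l)$ over $0\le l\le j$ gives $jf(j)\le4\sum_{l\le j}f(l)$. Hence $m\sum_{j<m}f(j)\le5\sum_{j<m}(m-j)f(j)$ for every $m\ge1$. In other words,
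\[
\sum_{j<m}f(j)\le5\min_{v\in\C}\sum_{j<m}|e^{ij\varphi}-v|^2 .
\]
Taking nonnegative combinations, we see that the same inequality holds with any nonincreasing weights.

The sequence $\pi_j$ is unimodal, so $\tilde\pi_j=\min\{\pi_j,\pi_0\}$ is nonincreasing. Moreover $\tilde\pi_j\le\pi_j\le\Gamma\tilde\pi_j$, where $\Gamma=\max_j\pi_j/\pi_0$. Therefore
\begin{equation}\label{poi}
2(P_0-\Re P)=\sum_j\pi_jf(j)\le5\Gamma\min_v\sum_j\pi_j|e^{ij\varphi}-v|^2=\frac{5\Gamma}{P_0}\big(P_0^2-|P|^2\big).
\end{equation}

We claim that $5\Gamma\le P_0$. Since $1+\theta\eps_0\ge b_0^\theta$ for $\theta\in[0,1]$, and $kz\ge b_0^2X$,
\[
P_0=2kz\int_0^1(1-\theta)(1+\theta\eps_0)^{k-1}\dd\theta\ge2X\,\frac{e^t-1-t}{t^2}.
\]
If $t\le1$, then $\Gamma=1$ and $P_0\ge X\ge6$. If $1\le t\le3.75$, then $\Gamma\le e^{t-1}/t$ and $X\ge4$. On this interval $1-(1+t)e^{-t}\ge0.235t$, by concavity and a check at the two ends. So $P_0\ge1.88e^t/t\ge5\Gamma$.

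Now (\ref{poi}) gives $2(P_0-\Re P)\le P_0^2-|P|^2$, which is the statement.
\end{proof}

At these points $\eps_0\le0.02$, $r\le0.08$ and $K\le0.0034$. If $\delta\le0.01$, then $2|\eps|\le0.21$, and Lemma \ref{poinc} gives $|V|\le V_0+(P_0-0.79)\delta$. If $\delta\ge0.01$, then (\ref{V2}) gives
\[
|V|\le V_0+2K+2r\sqrt{b_0\delta}+3.2\delta\le V_0+6\delta .
\]
We have $L\ge11.9$, and $\rho\le4$ by (\ref{rho}), so $6+\rho<L$. By Lemma \ref{crit}, it remains to show that $P_0+\rho<L+0.79$.

Summing the geometric series,
\[
\frac{P_0}{zh}=\frac2d\Big(1+\frac1{\eps_0}-\frac k{e^t-1}\Big)\le n(t)+0.01 .
\]
So it is enough to check that
\[
\frac{zh}L\Big(L\big(n(t)+0.01\big)+1.031\,t\,p(t)\Big)<L+0.79 .
\]
For $t\le0.5$, this follows from $zh\le0.91L$. For $0.5\le t\le3.75$, it follows from $zh\le L$ and
\[
1.031\,t\,p(t)<11.9\,\big(0.99-n(t)\big)+0.79 .
\]
In this last inequality the left side is convex, the right side is concave, and it holds at both ends.

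\subsection{The Other Points}

\begin{lemma}\label{far}
If $d\eps_0\ge3.3$ and $K<F$, then $|V|\le V_0+C\delta$ with
\[
C=3.2+\frac{d^2K/2+2b_0r^2/F}{1-K/F}.
\]
\end{lemma}

\begin{proof}
We have $V_0=F-K>0$ and $(\Im b)^2\le b_0\delta$. Hence
\[
|Fe^{id\varphi}-K-2ir\Im b|^2\le V_0^2+4r^2b_0\delta+F\big[2K(1-\cos d\varphi)-4r\Im b\,\sin d\varphi\big].
\]
We claim that the bracket is at most $d^2K\delta$. If $|d\varphi|\le\pi$, this holds because $\Im b\,\sin d\varphi\ge0$. Otherwise $\delta/b_0\ge9.86/d^2$. Since $K\ge r\eps_0\ge3.3r/d$, the bracket is then at most
\[
4K+4r\sqrt{b_0\delta}\le(0.41+0.39)\,d^2K\delta .
\]
Conclude with (\ref{V2}) and $\sqrt{V_0^2+v}\le V_0+v/(2V_0)$.
\end{proof}

\textbf{Points of type I with $t\ge3.75$.} Put $Y=dz\ge X$, $E=1.031t$ and $\bar K=Y+YE+E^2/2$. Then
\[
d^2F\ge2Ye^t,\qquad d^2K\le2\bar K,\qquad dr\le Y+E,\qquad L\ge zh\ge Y(e^t-1)/E .
\]
By Lemma \ref{far} and (\ref{rho}),
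\[
\frac{C+\rho}L\le\frac E{Y(e^t-1)}\left[3.2+E\,p(t)+\frac{\bar K+1.06\,(Y+E)^2/(Ye^t)}{1-\bar K/(Ye^t)}\right].
\]
Both $\bar K/(Ye^t)$ and the right side decrease in $Y$, and in $t$ for $t\ge3.75$. By Lemma \ref{Xlow}, it is enough to evaluate them at
\[
(t,Y)=(3.75,\,3.85),\qquad(4,\,3.28),\qquad(5,\,1.25).
\]
At these points $\bar K/(Ye^t)<0.17$, and the right side is below $0.94$, $0.88$ and $0.91$ respectively. So Lemma \ref{crit} applies.

\textbf{The last arc.} Here $L=\Lambda\ge x^4/5.77^2$ and (\ref{typeII}) holds. In particular $d\eps_0\ge3.3$, and
\[
d^2F\ge2d\eps_0L\ge6.6L,\qquad\rho\le1.115\,d\eps_0\,p(t)\le1.17x .
\]
Also $dr=d(T-b_0)\le2.062x-3.3$. As $y\le z$,
\[
d^2K\le(dr)^2+2dz-(dz)^2\le(dr)^2+1\le1.35L .
\]
Lemma \ref{far} gives $C\le0.85L+3.8$. Since $0.15L>3.8+1.17x$ for $x\ge8.3$, Lemma \ref{crit} applies. This completes the proof of (b).

Finally, at $\mathsf P_2$ the inequalities $K<F$ and $C+\rho<L$ are strict. They persist when $L$ varies slightly with $T$ and $b_0$ fixed, which proves (d). The proof of Proposition \ref{contour} is complete. \qed

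\medskip
\noindent\textbf{Remark.} The value $200$ comes from the simplifications in the last two sections. Exploratory calculations, which are not proofs, suggest that a real path with $\Psi\le\Sigma$ exists down to about $d=40$, but not at $d=20$ or $d=30$. Reaching $d=20$ would then need a finer random variable than $Y_j$.

\end{document}
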